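\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Sharp Recovery Thresholds for Linear Programming on Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the weak threshold of $\ell_1$ minimization for sparse measurement matrices with a fixed number $d\geq3$ of ones in each column. Below the threshold, a signal with random support and signs is recovered exactly and stably. Above it, recovery fails. The threshold is given by a density evolution equation whose messages are convex functions of one real variable. It depends only on the degrees, and is the same for random graphs and for all locally tree-like graphs whose small sets have expansion coefficient above $1/2$.

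For non-negative signals the same equation gives the threshold of stable recovery. It also gives the exact threshold of linear programming decoding for regular LDPC codes on the binary symmetric channel. Finally, we show that a sufficiently large constant $d$ allows recovery at any sparsity level below the Donoho--Tanner threshold of Gaussian matrices, for both signed and non-negative signals.
\end{abstract}

\section{Introduction}

We study the recovery of a sparse vector $x\in\R^n$ from $m=\beta n$ measurements $Ax$ by linear programming, when $A$ is the adjacency matrix of a bipartite graph with constant left degree $d$. Such a matrix can be stored and applied in linear time. The question is what fraction $\alpha$ of the entries of a typical signal may be nonzero.

For Gaussian matrices the answer is known exactly \cite{DT,Donoho}. When $m=n/2$, for example, the threshold is $\alpha\approx0.193$ for signed vectors and $\alpha\approx0.279$ for non-negative ones. The Gaussian answer extends to many dense ensembles \cite{BLM,OT}, but the hypotheses of those theorems exclude matrices of constant column weight.

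Berinde et al.~\cite{BGIKS} proved that expanders work with the optimal order of measurements, and saw a transition close to the Gaussian one in experiments. Khajehnejad, Dimakis, Xu and Hassibi \cite{KDXH} singled out the lack of sharp thresholds for expanders, and obtained lower bounds for non-negative signals and perturbed adjacency matrices. Further bounds come from finer expansion estimates \cite{BT} and from a reduction to channel coding \cite{DSV}. These are sufficient conditions without a matching converse. To our knowledge, even the existence of a limiting threshold for fixed $d$ was open.

The situation has been the same for linear programming (LP) decoding of LDPC codes \cite{FWK}. Lower bounds on its threshold come from expansion \cite{DDKW} and from large girth \cite{ADS}, and upper bounds from explicit pseudocodewords \cite{VK}. The two sides do not meet.

\medskip
\noindent\textbf{Contributions.}
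We define a number $\alpha^*$ by a distributional fixed point equation that involves only the degrees of the graph. For every $d\geq 3$ we prove the following.
\begin{enumerate}
\item For signed signals, $\ell_1$ minimization succeeds with high probability when $\alpha<\alpha^*$ and fails with high probability when $\alpha>\alpha^*$ (Theorem \ref{thm:main}).
\item For non-negative signals, recovery is exact and stable below the corresponding $\alpha^*$, and is not stable above it (Theorem \ref{thm:main}). The matrix need not be perturbed.
\item LP decoding of regular LDPC codes has a sharp threshold, given by an equation of the same form (Theorem \ref{thm:ldpc}).
\item As $d\to\infty$, both recovery thresholds are asymptotically at least the Gaussian ones (Theorem \ref{thm:DT}).
\end{enumerate}

The equation computes the normalized value of a penalized convex program. This part of the argument follows the objective method \cite{AS}. The closest earlier result we know is due to Gamarnik \cite{Gamarnik}, who used local weak convergence to prove a threshold for the feasibility of sparse random linear inequalities up to $o(n)$ violation. The main difficulty here is that a value known up to $o(n)$ does not decide exact recovery, in either direction.

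Below the threshold, we use expansion to show that null vectors cannot concentrate on small sets, and then remove the error term by thinning the support. The thinning argument uses Mendelson's small-ball method \cite{Mendelson} and an averaging idea from the excess lemma of Bazzi, Ghazi and Urbanke \cite{BGU}. Above the threshold, we must turn an approximate null vector into an exact one. We do this by subtracting two approximate solutions found by the pigeonhole principle, much as in the partial coloring method \cite{Spencer}, and by applying L\"uck's bound on the small eigenvalues of integer matrices \cite{Luck}.

\section{Problem Formulation}\label{sec:problem}

Let $A$ be an $m\times n$ zero-one matrix with $d\geq3$ ones in each column, where $m/n\to\beta\in(0,1)$. We identify $A$ with a bipartite graph on columns $j$ and rows $b$, and write $\Gamma(T)$ for the neighborhood of a set $T$. We put $s^-=\max(-s,0)$, and ``w.h.p.'' means with probability $1-o(1)$ as $n\to\infty$.

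Let $D$ be a random non-negative integer with mean $d/\beta$, and define $\hat D$ by $\Prob[\hat D=k]=(k+1)\Prob[D=k+1]/\E D$. Let $\mathcal T$ be the following random tree. Its root is a column with $d$ children. Each row has an independent number $\hat D$ of children, and each column other than the root has $d-1$ children.

\begin{definition}
A sequence of matrices $A=A_n$ is \emph{admissible} if the following hold for some constants $C_0$, $u_0>0$ and $\epsilon_0<1/2$.
\begin{enumerate}
\item[(A1)] For each $R$, the ball of radius $R$ around a uniformly random column converges in law to the ball of radius $R$ in $\mathcal T$.
\item[(A2)] $\sum_b e^{\deg b}\leq C_0n$.
\item[(A3)] $|\Gamma(T)|\geq(1-\epsilon_0)d|T|$ for every set $T$ of at most $u_0n$ columns.
\end{enumerate}
\end{definition}

In the \emph{left-regular ensemble} each column chooses a uniformly random set of $d$ rows, independently, and $D$ is Poisson. In the \emph{biregular ensemble} $D>d$ is a constant and the graph is uniform among $(d,D)$-regular graphs. Both are admissible outside events of probability $o(1)$; see Appendix \ref{app:random}. Our theorems therefore apply to both.

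Let $\xi\in\{0,\pm1\}^n$ have independent entries, equal to $1$ and $-1$ with probability $\alpha/2$ each. We call $\alpha$ the density and write $S$ for the support of $\xi$. There are two cases.
\begin{itemize}
\item In the \emph{signed case}, $x$ is any vector with sign pattern $\xi$, and the decoder minimizes $\|z\|_1$ subject to $Az=Ax$. A \emph{competitor} is a vector $z$ with $\|z\|_1\leq\|x\|_1$.
\item In the \emph{non-negative case}, $x\geq0$ is any vector with support $S$, and the decoder also imposes $z\geq0$. Since the column sums are constant, every feasible point is optimal. A competitor is any $z\geq0$. The signs of $\xi$ are only auxiliary randomness here.
\end{itemize}
We say that $x$ is \emph{recovered} if it is the unique minimizer. We say that it is \emph{$C$-stable} if
\[
\|z-x\|_1\leq C\|Az-Ax\|_1\qquad\text{for every competitor } z.
\]
Stability implies recovery. It also implies that, given $y=Ax+e$ with $\|e\|_1\leq\eta$, the decoder with the relaxed constraint $\|Az-y\|_1\leq\eta$ has error at most $2C\eta$.

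\section{Null Space Characterization and Expansion}

Define
\[
h_\xi(w)=\ip{\xi}{w}+\|w_{S^c}\|_1\quad\text{(signed case)},\qquad
h_\xi(w)=\|w^-_{S^c}\|_1\quad\text{(non-negative case)}.
\]
The vector $x+tw$ is a competitor for some $t>0$ exactly when $h_\xi(w)\leq0$. This gives the usual null space condition: $x$ is recovered if and only if $h_\xi>0$ on $\ker A\setminus\{0\}$. Likewise, $x$ is $C$-stable if and only if $h_\xi(w)\leq0$ implies $\|w\|_1\leq C\|Aw\|_1$.

We will twice use the following consequence of the bounded differences inequality, in which $\dist_H$ is Hamming distance:
\begin{equation}\label{eq:iso}
\Prob[\xi\in\mathcal E]\geq e^{-u^2n/2}\quad\Longrightarrow\quad
\Prob[\dist_H(\xi,\mathcal E)>un]\leq e^{-u^2n/2}.
\end{equation}

\subsection{Null Vectors of Expanders Are Spread}

Define the defect of $w$ at a row $b$, and its total defect, by
\[
\Delta_b(w)=\Big(2\max_{j\in\Gamma(b)}|w_j|-\sum_{j\in\Gamma(b)}|w_j|\Big)_+,\qquad
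\Delta(w)=\sum_b\Delta_b(w)\leq\|Aw\|_1 .
\]
Throughout the paper,
\[
\psi(s)=|s|\log(1+|s|).
\]
This function is strictly convex and superlinear, and $\psi(s)=o(|s|)$ at $0$. We use it in place of $s^2$ because null spaces of sparse random matrices are not spread in the $\ell_2$ sense \cite{GMM}.

\begin{lem}\label{lem:spread}
Let $A$ be admissible and $\gamma=(1-2\epsilon_0)d$. There is a constant $C_1$ such that the following hold with $\omega(u)=C_1/\log^3(e^3/u)$.
\begin{enumerate}
\item For all $w$ and all nonempty $T$, $\ \|w_T\|_1\leq\omega(|T|/n)\|w\|_1+\Delta(w)/\gamma$.
\item If $\|w\|_1\leq n$, there is a vector $w'$ with $\|w-w'\|_1\leq\Delta(w)/\gamma$ and $\sum_j\psi(tw'_j)\leq nt\,\iota(t)$ for all $t>0$. Here $\iota$ does not depend on $n$ or $w$, and $\iota(t)\to0$ as $t\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with the ordering argument of \cite{BGIKS}. Let $|T|\leq u_0n$ and order $T$ by decreasing $|w_j|$. Give an edge $(j,b)$ the weight $|w_j|$, and call it \emph{first} if $j$ is the earliest neighbor of $b$ in $T$. By (A3), every initial segment of $k$ columns has at least $(1-\epsilon_0)dk$ first edges. Summation by parts shows that the first edges have total weight at least $(1-\epsilon_0)d\|w_T\|_1$. The other edges of $T$ have total weight at most $\epsilon_0d\|w_T\|_1$.

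At each row $b\in\Gamma(T)$, the weight of the first edge is at most $\Delta_b(w)$ plus the weight of all other edges at $b$. With $T'=\Gamma(\Gamma(T))$, summing over $b$ gives
$\gamma\|w_T\|_1\leq\Delta(w)+d\|w_{T'\setminus T}\|_1$. Equivalently,
\begin{equation}\label{eq:grow}
\|w_T\|_1-\frac{\Delta(w)}\gamma\leq\frac d{d+\gamma}\Big(\|w_{T'}\|_1-\frac{\Delta(w)}\gamma\Big).
\end{equation}
By (A2) and Jensen's inequality, $|T'|\leq|\Gamma(T)|\log(C_0n/|\Gamma(T)|)\leq d|T|\log(C_0n/|T|)$. Starting from $|T|=un$ with $u$ small, we can therefore apply (\ref{eq:grow}) at least $\log(u_0/u)/\log(d\log(C_0/u))$ times. The resulting factor tends to zero faster than any power of $1/\log(1/u)$. This proves the first statement, after enlarging $C_1$ to cover the remaining $u$.

If $\|w\|_1\leq\Delta(w)/\gamma$, take $w'=0$. Otherwise clip the entries of $w$ to $[-c,c]$, where $c\leq\|w\|_\infty$ is chosen so that exactly $\Delta(w)/\gamma$ of the $\ell_1$ mass is removed. Let $k_0$ be the number of entries with $|w_j|\geq c$. The function $Q(u)=\omega(u)/u$ is decreasing on $(0,1]$. For $k\geq k_0$, the first statement shows that the $k$th largest $|w'_j|$ is at most $Q(k/n)$. The same holds for $k<k_0$, because the $k_0$ largest values are equal. So we may take $\iota(t)=\int_0^1Q\log(1+tQ)\,du$. This is finite, and it tends to $0$ by dominated convergence.
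\end{proof}

\subsection{From Approximate to Exact Recovery}

The next lemma shows that an approximate null space condition becomes a strict one when the density is lowered. Put $\chi(s)=|s|$ in the signed case and $\chi(s)=s^-$ in the non-negative case.

\begin{lem}\label{lem:thin}
Let $0<\alpha'<\alpha<1$. There is $\zeta>0$, depending only on $\alpha$ and $\alpha'$, with the following property. Let $A$ be admissible and let $C\geq1$ be a constant. Put $a=1$ in the signed case and $a=C$ in the non-negative case. Suppose that for large $n$, with probability at least $1-\zeta$ at density $\alpha$,
\begin{equation}\label{eq:approx}
-\ip\xi w\leq a\sum_{j\notin S}\chi(w_j)+\zeta\|w\|_1+C\|Aw\|_1\qquad\text{for all }w.
\end{equation}
Then there are constants $c,C'>0$ such that, with probability $1-e^{-\Omega(n)}$ at density $\alpha'$,
\begin{equation}\label{eq:strict}
c\|w\|_1\leq h_\xi(w)+C'\|Aw\|_1\qquad\text{for all }w.
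\end{equation}
\end{lem}

\begin{proof}
Set $\epsilon=1-\alpha'/\alpha$, $q=(\alpha-\alpha')/(1-\alpha')$, $\kappa=\epsilon q/100$ and $\zeta=\kappa^2$. Let $\delta_j$ be independent Bernoulli variables of mean $\epsilon$, and let $\xi'_j=(1-\delta_j)\xi_j$. Then $\xi'$ has density $\alpha'$; call its support $S'$. Define
\[
\N=\{w:\|w\|_1=1,\ \|Aw\|_1\leq\zeta/C\},\qquad
\N_S=\Big\{w\in\N:\sum_{j\notin S}\chi(w_j)\leq\kappa/a\Big\}\cup\{0\}.
\]
By (\ref{eq:approx}), $\E\sup_{\N_S}\ip{-\xi}{w}\leq\kappa+3\zeta\leq4\kappa$. Given $S$, the $\xi_j$ with $j\in S$ are independent uniform signs. Symmetrization and the contraction principle \cite{LT} therefore give
\begin{equation}\label{eq:contraction}
\E\sup_{w\in\N_S}\sum_{j\in S}(\epsilon-\delta_j)\chi(w_j)\leq8\kappa .
\end{equation}
Every $w\in\N$ has $\sum_j\chi(w_j)\geq1/3$, because $d|\sum_jw_j|\leq\|Aw\|_1$. If some $w\in\N$ has $\sum_{j\notin S'}\chi(w_j)\leq\kappa/a$, then $w\in\N_S$ and the sum in (\ref{eq:contraction}) is at least $\epsilon/3-\kappa\geq\epsilon/4$. So, with probability at least $1-32\kappa/\epsilon$,
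\begin{equation}\label{eq:off}
\sum_{j\notin S'}\chi(w_j)>\kappa/a\qquad\text{for all }w\in\N .
\end{equation}

In the non-negative case, (\ref{eq:off}) is a lower bound for $h_{\xi'}$ on $\N$. In the signed case, let $Z=\sup_{\N\cup\{0\}}(-h_\xi)$, so that $\E Z\leq3\zeta$. Given $\xi'$, each $j\notin S'$ belongs to $S$ with probability $q$ and then has a uniform sign. Hence, for all $w\in\N$,
\[
h_{\xi'}(w)-q\|w_{(S')^c}\|_1=\E[h_\xi(w)\mid\xi']\geq-\E[Z\mid\xi'] .
\]
With probability at least $1-6\kappa/q$ we have $\E[Z\mid\xi']\leq q\kappa/2$. Together with (\ref{eq:off}), this gives $h_{\xi'}\geq q\kappa/2$ on $\N$.

For $\ell_1$ unit vectors outside $\N$, inequality (\ref{eq:strict}) is trivial when $c\leq 1$ and $C'\geq2C/\zeta$. Thus in both cases (\ref{eq:strict}) holds with probability at least $1/2$. By Lemma \ref{lem:spread}, changing at most $un$ entries of $\xi'$ changes $h_{\xi'}(w)$ by at most $2\omega(u)\|w\|_1+2\|Aw\|_1/\gamma$. Choose $u$ with $2\omega(u)\leq c/2$ and apply (\ref{eq:iso}). This gives the claim with constants $c/2$ and $C'+2/\gamma$.
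\end{proof}

\section{The Weak Threshold}\label{sec:threshold}

\subsection{Density Evolution}

Fix $\lambda\geq1$. Define the column potentials $V_{\pm1}(s)=\psi(s)\pm s$. In the signed case let $V_0(s)=\psi(s)+|s|$. In the non-negative case let $V_0(s)=\psi(s)$ for $s\geq0$ and $V_0(s)=+\infty$ for $s<0$. The row potential is
\begin{equation}\label{eq:U}
U(s_1,\dots,s_k)=\lambda\big(\sqrt{1+r^2}-1\big),\qquad r=r(s_1,\dots,s_k)=|s_1+\dots+s_k|.
\end{equation}

Let $\mathcal M$ be the set of convex $\lambda$-Lipschitz functions $f:\R\to\R$ with $f(0)=0$. Let $\pi$ be a probability law on $\mathcal M$. Draw independent $f_1,f_2,\dots$ from $\pi$ and an independent potential $V$ distributed as $V_{\xi_1}$. Put
\begin{equation}\label{eq:var}
\varphi=V+f_1+\dots+f_{d-1}.
\end{equation}
With independent copies $\varphi_i$ of $\varphi$ and an independent $\hat D$, put
\begin{equation}\label{eq:chk}
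F(s)=\min_{s_1,\dots,s_{\hat D}}\Big[U(s,s_1,\dots,s_{\hat D})+\sum_{i=1}^{\hat D}\varphi_i(s_i)\Big].
\end{equation}
We call $\pi$ a \emph{fixed point} if $F-F(0)$ has law $\pi$. For a fixed point, define
\begin{equation}\label{eq:Phi}
\Phi(\alpha,\lambda)=\beta\,\E\min_{s_1,\dots,s_D}\Big[U(s_1,\dots,s_D)+\sum_{i=1}^D\varphi_i(s_i)\Big]
-(d-1)\,\E\min_s\Big[V(s)+\sum_{l=1}^df_l(s)\Big].
\end{equation}
This is the Bethe formula for the minimum of the convex function
\[
H_\xi(w)=\sum_jV_{\xi_j}(w_j)+\sum_bU(w_{\Gamma(b)}).
\]

\begin{lem}\label{lem:bethe}
A fixed point exists. For every fixed point and every admissible sequence, $n^{-1}\min H_\xi\to\Phi(\alpha,\lambda)$ in probability. In particular, $\Phi(\alpha,\lambda)$ does not depend on the choice of fixed point.
\end{lem}

The proof is in Appendix \ref{app:bethe}. The lemma shows that $\Phi(\alpha,\lambda)$ is at most $0$ and is nondecreasing in $\lambda$. We can therefore define
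\begin{equation}\label{eq:threshold}
\Phi(\alpha)=\lim_{\lambda\to\infty}\Phi(\alpha,\lambda),\qquad
\alpha^*=\sup\{\alpha\in[0,1):\Phi(\alpha)=0\}.
\end{equation}
In each of the two cases, $\alpha^*$ depends only on $d$ and the law of $D$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $A$ be admissible and $0<\alpha<1$.
\begin{enumerate}
\item In both cases, if $\alpha<\alpha^*$, there is a constant $C$ such that with probability $1-e^{-\Omega(n)}$ the signal is $C$-stable, and hence is recovered exactly.
\item In the signed case, if $\alpha>\alpha^*$, then w.h.p.\ there is a vector $z$ with $Az=Ax$ and $\|z\|_1<\|x\|_1$.
\item In the non-negative case, if $\alpha>\alpha^*$, then for every constant $C$, w.h.p.\ the signal is not $C$-stable.
\end{enumerate}
\end{thm}

\begin{remark}
We have $0<\alpha^*\leq\beta$. Indeed, Lemma \ref{lem:spread} gives (\ref{eq:strict}) for all supports of small enough density, while more than $m$ columns are always dependent.

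Part 1 is proved in the form (\ref{eq:strict}), which also covers approximately sparse signals. If $x$ is allowed nonzero entries outside $S$ (non-negative ones in the second case), every competitor satisfies $h_\xi(z-x)\leq2\|x_{S^c}\|_1$. Hence $\|z-x\|_1=O(\|x_{S^c}\|_1+\|Az-Ax\|_1)$.
\end{remark}

\subsection{Recovery Below the Threshold}

\begin{proof}[Proof of part 1]
By (\ref{eq:threshold}) and Lemma \ref{lem:thin}, it is enough to show the following. If $\Phi(\alpha)=0$ and $\zeta>0$, then for some constant $C$, inequality (\ref{eq:approx}) holds w.h.p.

Choose $t>0$ with $\iota(t)\leq\zeta/3$, and then $\lambda$ with $\Phi(\alpha,\lambda)>-\zeta t/3$. By Lemma \ref{lem:bethe}, w.h.p.\ $\min H_\xi\geq-\zeta tn/3$.

Let $\|w\|_1=n$. Inequality (\ref{eq:approx}) is trivial unless $\|Aw\|_1\leq n/C$ and, in the non-negative case, $\|w^-_{S^c}\|_1\leq n/C$. Assume these bounds and take $w'$ from Lemma \ref{lem:spread}. In the non-negative case, also replace the negative entries of $w'_{S^c}$ by zero. Then $\|w-w'\|_1$ and $\|Aw'\|_1$ are both $O(n/C)$. Since $U\leq\lambda r$,
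\[
-\frac{\zeta n}3\leq\frac{H_\xi(tw')}t\leq\ip\xi w+a\sum_{j\notin S}\chi(w_j)+\frac{\zeta n}3+O(\lambda n/C).
\]
For large $C$ this gives (\ref{eq:approx}).
\end{proof}

\subsection{Failure Above the Threshold}

Let $w(\xi)$ be the unique minimizer of $H_\xi$. Since $H_\xi(0)=0$, it satisfies
\[
\sum_j\psi(w_j)+\sum_bU(w_{\Gamma(b)})\leq\|w\|_1\leq\tfrac12\sum_j\psi(w_j)+O(n).
\]
Also $r\leq U/\lambda+\sqrt{2U/\lambda}$. So there is an absolute constant $C_2$ such that, for every $\xi$ and $\lambda$,
\begin{equation}\label{eq:apriori}
\sum_j\psi(w_j)\leq C_2n,\qquad\|w\|_1\leq C_2n,\qquad\sum_br(w_{\Gamma(b)})\leq C_2n/\sqrt\lambda .
\end{equation}
The last sum is $\|Aw\|_1$. If $\alpha>\alpha^*$, then $c=-\Phi(\alpha)/2$ is positive. By Lemma \ref{lem:bethe}, for every fixed $\lambda$, w.h.p.
\begin{equation}\label{eq:negative}
H_\xi(w(\xi))\leq-cn.
\end{equation}

\begin{proof}[Proof of part 3]
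The vector $w=w(\xi)$ is non-negative outside $S$. By (\ref{eq:negative}) and (\ref{eq:apriori}), $\|w\|_1\geq cn$ and $\|Aw\|_1\leq C_2n/\sqrt\lambda$. For large $\lambda$ this rules out $C$-stability.
\end{proof}

For part 2 we need an exact null vector. Simply projecting $w(\xi)$ onto $\ker A$ is not enough, because $w(\xi)$ may have a few very large entries and $A$ may have small singular values. We will cancel both effects, using the fact that $w(\xi)$ depends continuously on $\xi$, uniformly in $\lambda$.

\begin{lem}\label{lem:cont}
In the signed case, for every $\epsilon>0$ there is $u>0$, independent of $n$ and $\lambda$, such that $\dist_H(\xi,\xi')\leq un$ implies $\|w(\xi)-w(\xi')\|_1\leq\epsilon n$.
\end{lem}

\begin{proof}
Write $w=w(\xi)$ and $w'=w(\xi')$, and let $T$ be the set where $\xi$ and $\xi'$ differ. By (\ref{eq:apriori}) and the superlinearity of $\psi$, we have $\|w_T\|_1+\|w'_T\|_1\leq\eta(u)n$, where $\eta(u)\to0$ as $u\to0$. Since $H_{\xi'}(w')\leq H_{\xi'}(w)$, it follows that $H_\xi(w')\leq H_\xi(w)+2\eta(u)n$.

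Let $J(s,s')=\frac12\psi(s)+\frac12\psi(s')-\psi(\frac{s+s'}2)$. From $H_\xi(\frac{w+w'}2)\geq H_\xi(w)$ and convexity we get $\sum_jJ(w_j,w'_j)\leq\eta(u)n$. For every $\epsilon'>0$ there is $K$ such that
\[
|s-s'|\leq\epsilon'(1+\psi(s)+\psi(s'))+KJ(s,s')\qquad\text{for all }s,s'.
\]
This follows from superlinearity outside a compact set and from strict convexity inside it. Sum over the coordinates, and choose first $\epsilon'$ and then $u$ small.
\end{proof}

\begin{proof}[Proof of part 2]
Let $\epsilon=\min(1,c/5)$ and take $u$ from Lemma \ref{lem:cont}. We attach to each $\xi$ a label with two parts.

The first part is the integer vector $k(\xi)$ obtained by rounding the entries of $w(\xi)$ that exceed $M_0$ in absolute value, and setting the others to zero. Here $M_0\geq1$ is a constant. This vector has at most $C_2n/M_0$ nonzero entries and $\ell_1$ norm at most $2C_2n$. We choose $M_0$ so large that there are at most $e^{u^2n/4}$ such vectors. Note that $\|w(\xi)-k(\xi)\|_\infty\leq M_0$.

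For the second part, let $W$ be the span of the eigenvectors of $A^TA$ with eigenvalues in $(0,\sigma^2]$, where $\sigma<1$. Let $P_W$ be the orthogonal projection onto $W$. The nonzero eigenvalues of $A^TA$ have sum $dn$, and their product is a positive integer. Hence $1\leq\sigma^{2\dim W}e^{dn}$, which is L\"uck's bound
\[
\dim W\leq\frac{dn}{2\log(1/\sigma)}.
\]
The ball of radius $M_0\sqrt n$ in $W$ has an $\epsilon\sqrt n$-net with at most $(3M_0/\epsilon)^{\dim W}$ points. We choose $\sigma$ so small that this is at most $e^{u^2n/4}$. The second part of the label is a net point nearest to $P_W(w(\xi)-k(\xi))$. None of $u$, $M_0$ and $\sigma$ depends on $\lambda$.

Some label occurs on a set $\mathcal E$ of probability at least $e^{-u^2n/2}$. The vectors $\xi$ and $-\xi$ have the same law. So by (\ref{eq:iso}), w.h.p.\ there are $\xi^1,\xi^2\in\mathcal E$ within Hamming distance $un$ of $\xi$ and $-\xi$ respectively. Put
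\[
v=w(\xi^1)-w(\xi^2).
\]
Since $w(-\xi)=-w(\xi)$, Lemma \ref{lem:cont} gives $\|v-2w(\xi)\|_1\leq2\epsilon n$. Since the two labels agree, $\|v\|_\infty\leq2M_0$ and $\|P_Wv\|_2\leq2\epsilon\sqrt n$. By Cauchy--Schwarz, (\ref{eq:apriori}) and (A2),
\[
\|Av\|_2^2\leq\|Av\|_1^{1/2}\Big(\sum_b(2M_0\deg b)^3\Big)^{1/2}=O(M_0^{3/2}\lambda^{-1/4}n).
\]
We fix $\lambda$ so large that this gives $\|Av\|_2\leq\sigma\epsilon\sqrt n$.

The component of $v$ orthogonal to both $\ker A$ and $W$ then has norm at most $\epsilon\sqrt n$. So the projection $v_0$ of $v$ onto $\ker A$ satisfies $\|v-v_0\|_1\leq\sqrt n\|v-v_0\|_2\leq3\epsilon n$. By (\ref{eq:negative}),
\[
h_\xi(v_0)\leq2h_\xi(w(\xi))+5\epsilon n\leq-cn<0 .
\]
Take $z=x+tv_0$ with $t>0$ small.
\end{proof}

\section{Linear Programming Decoding}

Now let $D>d\geq3$ be constants, and let the $(d,D)$-regular matrix $A$ be the parity check matrix of a binary code. A codeword is sent over the binary symmetric channel with crossover probability $\alpha$. Put $\xi_j=-1$ if bit $j$ is flipped and $\xi_j=1$ otherwise. The \emph{fundamental cone} is
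\[
\mathcal K=\{w\geq0:\Delta(w)=0\}.
\]
The transmitted word is the unique optimum of the LP decoder if and only if $\ip\xi w>0$ on $\mathcal K\setminus\{0\}$, and it is not an optimum if $\ip\xi w<0$ for some $w\in\mathcal K$ \cite{FWK,VK}.

We change the potentials as follows. Let $V_{\pm1}(s)=\psi(s)\pm s$ for $s\geq0$, and $V_{\pm1}(s)=+\infty$ for $s<0$. In (\ref{eq:U}), let $r$ be the Euclidean distance to the cone $\{s\in\R^D:s\geq0,\ 2\max_is_i\leq\sum_is_i\}$. Lemma \ref{lem:bethe} and the bounds (\ref{eq:apriori}) hold for these potentials with the same proofs. Define $\alpha^*_{\rm LP}$ by (\ref{eq:var})--(\ref{eq:threshold}).

\begin{thm}\label{thm:ldpc}
For every admissible sequence of $(d,D)$-regular codes, LP decoding succeeds w.h.p.\ if $\alpha<\alpha^*_{\rm LP}$ and fails w.h.p.\ if $\alpha^*_{\rm LP}<\alpha<1$.
\end{thm}

\begin{proof}
Suppose that $\Phi(\alpha)=0$ and $\alpha'<\alpha$. Let $Z$ be the maximum of $-\ip\xi w/n$ over $w\in\mathcal K$ with $\|w\|_1\leq n$. For such $w$, Lemma \ref{lem:spread} applies with $w'=w$, so $\min H_\xi\leq t\ip\xi w+nt\,\iota(t)$. Taking $t$ small and then $\lambda$ large shows that $\E Z\to0$.

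We can obtain $\xi$ from a noise vector $\xi'$ with parameter $\alpha'$ by setting each entry to $-1$ independently with probability $q=(\alpha-\alpha')/(1-\alpha')$. For every $w\in\mathcal K$ with $\|w\|_1=n$,
\[
(1-q)\ip{\xi'}w-qn=\E[\ip\xi w\mid\xi']\geq-n\,\E[Z\mid\xi'].
\]
W.h.p.\ $\E[Z\mid\xi']<q$, and then decoding succeeds at $\alpha'$.

Now suppose that $c=-\Phi(\alpha)/2>0$, and let $\epsilon=c/5$. W.h.p.\ the minimizer $w$ of $H_\xi$ has $\ip\xi w\leq-cn$. Let $w'_j=\min(w_j,M_0)$. By (\ref{eq:apriori}) we can choose $M_0$, independent of $\lambda$, so that $\|w-w'\|_1\leq\epsilon n$. This truncation does not increase any defect $\Delta_b$, and $\Delta_b(w')\leq M_0$.

Call a row \emph{bad} if $\Delta_b(w')>\epsilon$. Since $\Delta_b(w)\leq\sqrt D\,r(w_{\Gamma(b)})$, there are $O(n/(\epsilon\sqrt\lambda))$ bad rows. Let $2t_j+1$ be the graph distance from column $j$ to the set of bad rows, and put
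\[
v_j=2\max(\epsilon,M_02^{-t_j}).
\]
Within a row, the entries of $v$ differ by at most a factor of $2$. As $D\geq4$, every $i\in\Gamma(b)$ satisfies $\sum_{j\in\Gamma(b)\setminus\{i\}}v_j-v_i\geq v_i/2$. This slack is at least $\epsilon$ in every row and at least $M_0$ in the bad rows. Hence $w'+v\in\mathcal K$.

Only columns within a bounded distance of a bad row have $v_j>2\epsilon$. So $\|v\|_1\leq3\epsilon n$ for large $\lambda$, and $\ip\xi{w'+v}\leq-cn+4\epsilon n<0$.
\end{proof}

\section{Comparison with Gaussian Measurements}

We return to compressed sensing. Write $\alpha^*(d,\beta)$ for the threshold (\ref{eq:threshold}) of the left-regular ensemble. The Donoho--Tanner threshold $\alpha_{\rm DT}(\beta)$ is the solution $\alpha$ of
\begin{equation}\label{eq:DT}
\beta=\inf_{\tau>0}\big[\alpha(1+\tau^2)+\nu(1-\alpha)\,\E(g-\tau)_+^2\big].
\end{equation}
Here $g$ is standard normal, $\nu=2$ in the signed case and $\nu=1$ in the non-negative case \cite{DT,Donoho,DMM}.

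\begin{thm}\label{thm:DT}
In both cases, $\liminf_{d\to\infty}\alpha^*(d,\beta)\geq\alpha_{\rm DT}(\beta)$ for every $\beta\in(0,1)$.
\end{thm}

For example, there is a constant $d$ for which $n/2$ measurements with $d$ ones per column recover almost all non-negative vectors with $0.27n$ nonzero entries. Korada and Montanari \cite{KM} proved an equivalence between sparse and dense matrices for the normalized cost of the Lasso. Theorem \ref{thm:DT} concerns exact recovery. It follows from Lemma \ref{lem:thin} and the next lemma, which is proved in Appendix \ref{app:gauss}.

\begin{lem}\label{lem:box}
Fix $\beta'<\beta$ and $L,\zeta>0$. There are $d_0$ and $C$ such that the following holds in the left-regular ensemble for each $d\geq d_0$. Let $I_1,\dots,I_n\subset[-L,L]$ be nonempty closed intervals with $\sum_j\E\dist(g,I_j)^2\leq\beta'n$. Then, with probability $1-o(1)$ uniformly in the intervals,
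\[
\max_{p\in I_1\times\dots\times I_n}\ip pw\geq-\zeta\|w\|_1-C\|Aw\|_1\qquad\text{for all }w.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:DT}]
Let $0<\alpha'<\alpha<\alpha_{\rm DT}(\beta)$, and take $\zeta$ from Lemma \ref{lem:thin}. Recall that $\zeta$ does not depend on $d$. Choose $\tau>0$ for which the bracket in (\ref{eq:DT}) is less than $\beta$.

In the signed case take $I_j=\{\tau\xi_j\}$ for $j\in S$, and $I_j=[-\tau,\tau]$ otherwise. The maximum in Lemma \ref{lem:box} is then $\tau h_\xi(w)$.

In the non-negative case take $I_j=\{\tau+\kappa\xi_j\}$ for $j\in S$, and $I_j=[-L,\tau]$ otherwise, with $\kappa>0$ small and $L$ large. The maximum is then
\[
\tau\sum_jw_j+\kappa\ip\xi w+(L+\tau)\|w^-_{S^c}\|_1,
\]
and the first term is at most $\tau\|Aw\|_1$.

In both cases the law of large numbers shows that, for some $\beta'<\beta$, the hypothesis of Lemma \ref{lem:box} holds w.h.p. Apply that lemma with $\tau\zeta$, respectively $\kappa\zeta$, in place of $\zeta$. For large $d$, it gives (\ref{eq:approx}) w.h.p.\ over $A$ and $\xi$. Lemma \ref{lem:thin} then gives stability at density $\alpha'$ for all but a fraction $o(1)$ of the matrices. By parts 2 and 3 of Theorem \ref{thm:main}, $\alpha'\leq\alpha^*(d,\beta)$.
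\end{proof}

\section{Conclusion}

We have shown that $\ell_1$ minimization and LP decoding on locally tree-like expanders have sharp thresholds, that density evolution determines them, and that constant column weight suffices to come arbitrarily close to the Gaussian recovery threshold.

Several questions remain. For non-negative signals our converse concerns stable recovery, and we have not excluded exact but unstable recovery above $\alpha^*$. Theorem \ref{thm:DT} is only a lower bound, although we expect the limit to equal $\alpha_{\rm DT}$. Formula (\ref{eq:threshold}) is not a closed form, and we have not evaluated it numerically. Finally, the method does not address the strong threshold, where all supports must be recovered at once.

\appendix

\section{Admissibility of the Random Ensembles}\label{app:random}

We may generate the biregular ensemble by the configuration model, since the result is simple with probability bounded away from zero. Convergence in probability in (A1) is standard for both ensembles. Condition (A2) is trivial in the biregular case. In the left-regular case it follows from Chebyshev's inequality, because the row degrees are negatively associated binomial variables of bounded mean.

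For (A3), expose the $ds\leq m/2$ edges of a set of $s$ columns one at a time. Each edge meets a previously reached row with conditional probability at most $2ds/m$. So the probability that some $s$-set has fewer than $(1-\epsilon)ds$ neighbors is at most
\begin{equation}\label{eq:union}
\Big[\frac{en}s\Big(\frac{2eds}{\epsilon m}\Big)^{\epsilon d}\Big]^s .
\end{equation}
Take $\epsilon=2/5$, so that $\epsilon d>1$. For small $u_0$ the bracket is at most $1/2$ for all $s\leq u_0n$, and it tends to $0$ for each fixed $s$. The sum of (\ref{eq:union}) over $s\leq u_0n$ is therefore $o(1)$.

For later use we note that, for any fixed $\epsilon>0$ and all large $d$, the same reasoning covers the range $s\leq\epsilon m/(20d)$.

\section{Proof of Lemma \ref{lem:bethe}}\label{app:bethe}

We use only the following properties of the potentials. There are finitely many column potentials. Each is strictly convex and continuous on its domain, which is $\R$ or $[0,\infty)$, and each is superlinear and vanishes at $0$. The row potential is symmetric, convex, non-negative and continuously differentiable, vanishes at $0$, and has partial derivatives bounded by $\lambda$.

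Choose $M$ such that every column potential exceeds $d\lambda|s|$ for $|s|>M$. In each minimization below, replacing a coordinate outside $[-M,M]$ by zero lowers the objective. So all minimizers have entries in $[-M,M]$.

\medskip
\noindent\emph{Existence.} The set $\mathcal M$ is compact under locally uniform convergence. The function $F-F(0)$ belongs to $\mathcal M$ and depends continuously on the input messages. The recursion is thus a continuous map of the compact convex set of laws on $\mathcal M$ into itself. It has a fixed point by the Schauder--Tychonoff theorem. From now on $\pi$ is any fixed point.

\medskip
\noindent\emph{Solutions on balls.} For $R\geq1$, let $\B_R(j)$ be the ball of radius $2R$ around a column $j$, and let $\B_R(b)$ be the ball of radius $2R+1$ around a row $b$. Balls include the marks $\xi$ of their columns.

Let $\B$ be such a ball and suppose that it is a tree. For each missing edge at a boundary column $i$, add a term $f(w_i)$ to the potentials in $\B$, where the $f$ are independent with law $\pi$. Let $w^\B$ minimize the total, and let $y^\B_{jb}=\partial_jU(w^\B_{\Gamma(b)})$. A bar will denote expectation over the boundary messages. If $j$ is not on the boundary, then $-\sum_by^\B_{jb}$ is a subgradient of $V_{\xi_j}$ at $w^\B_j$. Hence, for every $z$,
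\begin{align}
V_{\xi_j}(z_j)&\geq V_{\xi_j}(w^\B_j)-\sum_{b\in\Gamma(j)}y^\B_{jb}(z_j-w^\B_j),\label{eq:subV}\\
U(z_{\Gamma(b)})&\geq U(w^\B_{\Gamma(b)})+\sum_{j\in\Gamma(b)}y^\B_{jb}(z_j-w^\B_j).\label{eq:subU}
\end{align}

Now let $j$ be the root of $\mathcal T$ and $b$ one of its children. Consider the nested balls
\[
\B_1(j)\subset\B_1(b)\subset\B_2(j)\subset\B_2(b)\subset\cdots .
\]
Each is obtained from the previous one by attaching rows and their children at the boundary. Minimizing over those children replaces each new row by a message as in (\ref{eq:chk}). Since $\pi$ is a fixed point, these messages are independent with law $\pi$, up to additive constants. It follows that the law of $(w^\B_{\Gamma(b)},y^\B_{jb},\xi_j)$ is the same for all the balls, and that $\bar w^\B_j$ and $\bar y^\B_{jb}$ are bounded martingales along the sequence. By martingale convergence,
\[
\varepsilon_R:=\E\big|\bar w_j^{\B_R(j)}-\bar w_j^{\B_R(b)}\big|+\E\big|\bar y_{jb}^{\B_R(j)}-\bar y_{jb}^{\B_R(b)}\big|\longrightarrow0 .
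\]

Define $\Psi=\E V_{\xi_j}(w^\B_j)+d\,\E[U(w^\B_{\Gamma(b)})/\deg b]$. We check that $\Psi=\Phi(\alpha,\lambda)$. The value $w_j=w_j^\B$ minimizes $\varphi+f$, where $\varphi$ and $f$ are the independent messages from the two sides of the edge $(j,b)$. The second expectation in (\ref{eq:Phi}) therefore equals
\[
\mu=\E\varphi(w_j)+\E f(w_j)=\E V_{\xi_j}(w_j)+d\,\E f(w_j).
\]
By size-biasing, the first term of (\ref{eq:Phi}) is $d\,\E[U/\deg b]+d\,\E\varphi(w_j)$. Since $d\,\E\varphi(w_j)-(d-1)\mu=\E V_{\xi_j}(w_j)$, the two quantities agree.

\medskip
\noindent\emph{The finite graph.} Fix $R$. By (A1), only $o(n)$ edges have a neighborhood of radius $2R+2$ that is not a tree. Every term below is bounded per edge, because $U\leq\lambda M\deg b$ on $[-M,M]^{\Gamma(b)}$. So these edges contribute $o(n)$, and averages over the other edges converge to expectations on $\mathcal T$.

For an upper bound, take $z_j=\bar w_j^{\B_R(j)}$, or $z_j=0$ if that ball is not a tree. Apply Jensen's inequality to each $V_{\xi_j}(z_j)$. At a row $b$, replace each $z_j$ by $\bar w_j^{\B_R(b)}$, at a cost of $\lambda$ times the difference, and apply Jensen's inequality again. This gives
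\[
\limsup n^{-1}\E\min H_\xi\leq\Psi+d\lambda\varepsilon_R .
\]

For a lower bound, let $z$ minimize $H_\xi$. Apply (\ref{eq:subV}) with $\B=\B_R(j)$ at each column and (\ref{eq:subU}) with $\B=\B_R(b)$ at each row. Average over the boundary messages and add. The terms $y_{jb}w_j$ cancel in expectation, up to $o(n)$. The terms containing $z$ sum to
$\sum_{(j,b)}z_j(\bar y_{jb}^{\B_R(b)}-\bar y_{jb}^{\B_R(j)})$, and $|z_j|\leq M$. Therefore
\[
\liminf n^{-1}\E\min H_\xi\geq\Psi-dM\varepsilon_R .
\]
Letting $R\to\infty$ proves convergence of the expectation.

Finally, setting one coordinate of the minimizer to zero shows that changing one $\xi_j$ changes $\min H_\xi$ by a bounded amount. The bounded differences inequality gives convergence in probability. \qed

\section{Proof of Lemma \ref{lem:box}}\label{app:gauss}

We let each column choose its $d$ rows with replacement. For fixed $d$ there are no repetitions with probability bounded away from zero, so statements that hold w.h.p.\ carry over to the left-regular ensemble.

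Put $A_0=A-\E A$. For a unit vector $v$ and $y\in\{\pm1\}^m$, Hoeffding's inequality gives $\Prob[\ip y{A_0v}>t]\leq e^{-t^2/2d}$. Take $t=\sqrt{6dn}$ and a union bound over $y$ and a $\frac12$-net of the sphere. W.h.p., for all $v$ and $y$,
\begin{equation}\label{eq:norm}
\|A_0v\|_1\leq5\sqrt{dn}\,\|v\|_2,\qquad\|A_0^Ty\|_2\leq5\sqrt{dn}\,\|y\|_\infty .
\end{equation}

\medskip
\noindent\textbf{Step 1: spreading, uniformly in $d$.}
We claim that for every $\epsilon\in(0,1/8]$ there is $u_1>0$ such that, for all large $d$, w.h.p.
\begin{equation}\label{eq:uniform}
\|w_T\|_1\leq5\epsilon\|w\|_1+2\|Aw\|_1\qquad\text{for all }w\text{ and }|T|\leq u_1n .
\end{equation}

Let $s_0=\lfloor\epsilon m/(40d)\rfloor$. By Appendix \ref{app:random}, w.h.p.\ all sets of at most $2s_0$ columns have expansion coefficient at least $1-\epsilon$. For such a graph, the robust null space property \cite{BGIKS}, \cite[Chapter 13]{FR} states that
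\begin{equation}\label{eq:smallsets}
\|w_T\|_1\leq\frac{2\epsilon}{1-4\epsilon}\|w_{T^c}\|_1+\frac{\|Aw\|_1}{(1-4\epsilon)d}\leq4\epsilon\|w\|_1+\|Aw\|_1\qquad\text{for }|T|\leq s_0 .
\end{equation}

For larger sets we adapt the small-ball argument of \cite{LM}. Pair up the rows, leaving one out if $m$ is odd, and let $B$ be the matrix of differences of paired rows. Then $\|Bv\|_1\leq\min(\|Av\|_1,\|A_0v\|_1)$.

There is $c_1=c_1(\epsilon)>0$ such that w.h.p.\ every set of $s>s_0$ columns sends at least $sd/m$ edges to each of at least $c_1m$ pairs. Indeed, otherwise some set of $\lfloor3c_1m\rfloor$ rows receives at least half of its edges. For small $c_1$ and large $d$ this has probability at most
\[
\binom ns\binom m{\lfloor3c_1m\rfloor}2^{sd}(3c_1)^{sd/2}\leq(8\sqrt{3c_1})^{sd}\leq2^{-sd},
\]
where we used $sd\geq\epsilon m/40$.

Condition on the pair that each edge enters. The edges then carry independent uniform signs in $B$, so the rows of $B$ are independent. Write $v^*_s$ for the $s$th largest $|v_j|$. For $s>s_0$, the Paley--Zygmund inequality shows that at least $c_1m$ rows of $B$ each satisfy
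\begin{equation}\label{eq:smallball}
|(Bv)_b|\geq\tfrac12\sqrt{sd/m}\;v^*_s
\end{equation}
with probability at least $3/16$.

As $v$ ranges over the $\delta n$-sparse vectors and $t$ over $\R$, the sets $\{b:|(Bv)_b|\geq t\}$ take at most $\exp(O(\delta\log(1/\delta))n)$ values. This is because, for each support, they are determined by the signs of at most $m$ linear forms in at most $\delta n+1$ variables. By symmetrization and bounded differences, w.h.p.\ the sizes of all these sets are within $O(\sqrt{\delta\log(1/\delta)}\,n)$ of their means. So for a small constant $\delta=\delta(\epsilon,\beta)$, inequality (\ref{eq:smallball}) holds in at least $c_1m/8$ rows, for all $\delta n$-sparse $v$ and all $s>s_0$.

Apply this to the restriction $v$ of $w$ to its $\lfloor\delta n\rfloor$ largest entries. Since $\|w-v\|_2\leq\|w\|_1/\sqrt{\delta n}$, the bound (\ref{eq:norm}) gives
\[
\frac{c_1}{16}\sqrt{sdm}\;w^*_s\leq\|Bv\|_1\leq\|Aw\|_1+5\sqrt{d/\delta}\,\|w\|_1\qquad\text{for }s_0<s\leq\delta n .
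\]
Thus $\sum_{s_0<s\leq u_1n}w^*_s=O(\sqrt{u_1})(\|w\|_1+\|Aw\|_1)$ for $u_1\leq\delta$, with a constant independent of $d$. Together with (\ref{eq:smallsets}), this proves (\ref{eq:uniform}).

\medskip
\noindent\textbf{Step 2: bounded certificates for Gaussian matrices.}
Let $G$ be an $m\times n$ standard Gaussian matrix and let $I=I_1\times\dots\times I_n$. We claim that there are $u_2,K,c>0$, depending only on $\beta$ and $\beta'$, with the following property. For every subspace $E\subset\R^m$ of codimension at most $u_2n+1$, with probability at least $1-e^{-cn}$, we have $\|G\|\leq3\sqrt n$ and
\begin{equation}\label{eq:gausscert}
G^Ty/\sqrt m\in I\qquad\text{for some }y\in E\cap[-K,K]^m .
\end{equation}

Let $Y_1$ be the set of unit vectors in $E$ with entries at most $K/\sqrt m$ in absolute value. Let $g'\in\R^m$ and $g''\in\R^n$ be standard Gaussian vectors, and write $o_K(1)$ for quantities that vanish as $K\to\infty$. By \v Sid\'ak's inequality, $\Prob[\|P_Eg'\|_\infty\leq K/2]\geq\Prob[|g|\leq K/2]^m=e^{-o_K(1)m}$. By Gaussian concentration, w.h.p.\ $P_Eg'$ is therefore within distance $o_K(1)\sqrt m$ of a point of $E\cap[-K/2,K/2]^m$. Normalizing that point shows that
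\[
\E\max_{y\in Y_1}\ip{g'}y\geq\sqrt{\dim E}-o_K(1)\sqrt m .
\]
Gordon's min-max inequality \cite{Gordon} gives
\begin{align*}
\E\min_{\|w\|_2=1}\ \max_{y\in Y_1,\,p\in I}\ip{G^Ty-p}w
&\geq\E\max_{y\in Y_1}\ip{g'}y+\E\min_{\|w\|_2=1}\max_{p\in I}\ip{g''-p}w\\
&\geq\E\max_{y\in Y_1}\ip{g'}y-\E\dist(g'',I).
\end{align*}
Here $\E\dist(g'',I)\leq\sqrt{\beta'n}$. For small $u_2$ and large $K$, the right side is at least a positive constant times $\sqrt n$. The random variable on the left is $1$-Lipschitz in $G$, so it is positive except with exponentially small probability. When it is positive, no hyperplane separates $G^T\operatorname{conv}(Y_1)$ from $I$, and (\ref{eq:gausscert}) follows. The bound on $\|G\|$ is standard.

\medskip
\noindent\textbf{Step 3: replacing the columns.}
Choose $0<u\leq\min(u_1,u_2)$ with $\binom n{\lfloor un\rfloor}\leq e^{cn/4}$, and let $\eta>0$. Fix a set $T$ of $\lfloor un\rfloor$ columns and condition on those columns. Let $E$ be the subspace orthogonal to them and to the all-ones vector. Let $Y$ be an $\eta/3$-net of $E\cap[-K,K]^m$ in the sup norm, with $|Y|\leq(1+6K/\eta)^m$.

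Given vectors $a_j$ for $j\notin T$, define
\[
\Lambda(y)=\sum_{j\notin T}\min\{1,\dist(\ip{a_j}y,I_j)\},\qquad
Z=e^{-2\theta\eta n}+\sum_{y\in Y}e^{-\theta\Lambda(y)},\qquad\rho=\frac c{\theta\eta}.
\]
We take the constant $\theta$ so large that $(1+|Y|)^\rho\leq e^{cn/4}$.

Suppose first that the $a_j$ are the columns of $G/\sqrt m$. By Step 2, $\min_Y\Lambda\leq\eta n$ with probability at least $1-e^{-cn}$. On this event $Z^{-\rho}\leq e^{cn}$, and always $Z^{-\rho}\leq e^{2cn}$. Hence $\E Z^{-\rho}\leq2e^{cn}$.

Now replace the $a_j$ by the columns of $A/\sqrt d$ one at a time, as in Lindeberg's method. At step $j$, write $Z=Z_jX$, where $Z_j$ is defined like $Z$ with the $j$th summand of $\Lambda$ omitted. Given the other columns, $X\in[e^{-\theta},1]$ is a fixed convex combination of the constant $1$ and of $\theta$-Lipschitz functions of single inner products $\ip{a_j}y$. So its $k$th moment is an average of expectations of bounded Lipschitz functions of at most $k$ inner products.

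For a sparse column, these inner products form a normalized sum of $d$ independent centered random vectors with entries bounded by $K$. Their covariances $\ip y{y'}/m$ are the same as for a Gaussian column. By Lindeberg's central limit estimate, the two values of $\E X^k$ differ by an amount that tends to zero as $d\to\infty$, uniformly in $n$, $Y$ and the other columns. Approximating $X^{-\rho}$ by a polynomial on $[e^{-\theta},1]$ gives the same for $\E X^{-\rho}$, which is at least $1$. For large $d$, each replacement therefore multiplies $\E Z^{-\rho}$ by at most $e^{c/4}$.

For the sparse columns we obtain $\E Z^{-\rho}\leq2e^{5cn/4}$. If $\min_Y\Lambda>2\eta n$, then $Z^{-\rho}\geq e^{7cn/4}$, so this has probability at most $2e^{-cn/2}$. By a union bound, w.h.p.\ every $T$ has a vector $y\in Y$ with $\Lambda(y)\leq2\eta n$.

\medskip
\noindent\textbf{Step 4: conclusion.}
Given $w$, let $T$ index its $\lfloor un\rfloor$ largest entries in absolute value. Take the vector $y$ from Step 3 and put $v=A^Ty/\sqrt d=A_0^Ty/\sqrt d$. Then $v_T=0$, and $\|v\|_2\leq5K\sqrt n$ by (\ref{eq:norm}).

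Let $p_j$ be the point of $I_j$ nearest to $v_j$. At most $2\eta n$ indices outside $T$ have $|p_j-v_j|>1$. By Cauchy--Schwarz,
\[
\sum_{j\notin T}|p_j-v_j|\leq\eta_1n,\qquad\eta_1=2\eta+(5K+L)\sqrt{2\eta}.
\]
Outside $T$ we have $|w_j|\leq\|w\|_1/(un)$. Therefore
\[
|\ip pw|\leq K\|Aw\|_1+L\|w_T\|_1+\frac{\eta_1}u\|w\|_1 .
\]
Choose $\epsilon$ with $5L\epsilon\leq\zeta/2$. This fixes $u$. Then choose $\eta$ with $\eta_1\leq u\zeta/2$, and finally take $d$ large. By (\ref{eq:uniform}), the lemma holds with $C=K+2L$. \qed

\end{document}
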